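\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\e{\varepsilon}
\def\s{\sigma}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\col}{col}

\begin{document}
\title{Kashin's theorem for sums of two characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kashin's theorem cannot be realized by selecting rows of the Fourier matrix. We show that it can be realized by adding the rows in pairs. The span of any $N$ uniformly bounded orthonormal functions has a subspace of any given codimension $m$ that is spanned by two-term combinations of these functions, and on which the $L_1$ and $L_2$ norms are equivalent with a constant of the optimal order $\sqrt{(N/m)\log(2N/m)}$. This removes the dependence on $\log N$ from the theorem of Bourgain and Talagrand at every fixed ratio $N/m$. It yields Kashin frames of optimal level and sensing matrices with the optimal number of rows, both applied with one fast Fourier transform.
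\end{abstract}

\begin{IEEEkeywords}
Kashin's representations, bounded orthonormal systems, $\Lambda_1$ problem, uncertainty principles, hashing
\end{IEEEkeywords}

\section{Introduction}

A frame $(u_i)_{i=1}^N$ in $\C^n$ has Kashin's representations of level $K$ if every $x\in\C^n$ can be written as
$$
x=\sum_{i=1}^N a_iu_i,\qquad \max_i|a_i|\le \frac{K}{\sqrt N}\|x\|_2 .
$$
For a tight frame with bounded $K$, these coefficients are very tolerant to quantization and to losses. By the theorem of Kashin \cite{K}, in the sharp form due to Garnaev and Gluskin \cite{GG}, a random tight frame has a level that depends only on the redundancy $N/n$.

Lyubarskii and Vershynin \cite{LV} gave a simple iterative algorithm for such representations. Each iteration multiplies by the frame matrix, so one would like this matrix to consist of rows of the discrete Fourier transform (DFT). For such frames they obtained level $O(\log^2 n)$. They also recalled the $\Lambda_1$ problem, which asks whether a bounded level is possible.

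If rows may only be selected, it is not: arithmetic progressions are an obstruction (Observation~\ref{single}). The best known bound for selection at fixed redundancy is $O(\sqrt{\log N\log\log N})$. In this paper we allow the smallest possible amount of mixing and show that the whole loss disappears. We prove the following.

(a) Every bounded orthonormal system can be matched into pairs so that suitably signed sums span one Euclidean subspace of $L_1$ and the complementary differences span another. The constant depends only on the uniform bound. For the trigonometric system the same holds in infinite dimensions.

(b) In every codimension, two-term combinations span a subspace whose distortion has the order of the Garnaev--Gluskin bound, which is optimal among all subspaces of $\ell_1^N$.

(c) One DFT and $O(N)$ further operations give tight frames with Kashin's representations of optimal level, at any redundancy in $(1,2]$. They also give stable recovery of $k$-sparse vectors from $O(k\log(2N/k))$ measurements.

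Our constructions are random. We do not solve the other problem recalled in \cite{LV}, that of an explicit construction.

Section~\ref{s:results} states the main theorem and derives the splittings in (a). Section~\ref{s:proof} proves the underlying inequality. Section~\ref{s:frames} treats frames and sparse recovery.

\section{Kashin's theorem for binomials}\label{s:results}

Functions are complex valued and live on a probability space. Their norms are written $\|\cdot\|_{L_p}$, and norms of vectors are written $\|\cdot\|_p$. Given functions $\phi_1,\dots,\phi_N$, we put
$$
\hat f=(\langle f,\phi_i\rangle)_{i=1}^N\in\C^N .
$$
The letters $C,c$ denote positive absolute constants.

\subsection{Selecting characters}

Let $(\phi_i)_{i=1}^N$ be orthonormal, with $\|\phi_i\|_{L_\infty}\le L$. In dual form, the $\Lambda_1$ problem asks for a large subsystem on whose span
\begin{equation}\label{equiv}
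\|f\|_{L_2}\le K\|f\|_{L_1}.
\end{equation}
Bourgain and Talagrand (see \cite{T}) found subsystems of proportional size with $K=O(\sqrt{\log N\log\log N})$ for fixed $L$. Gu\'edon, Mendelson, Pajor and Tomczak-Jaegermann \cite{GMPT} showed that one may discard only $m$ functions, for any $m$, at the cost of further logarithms. The best bound we know is that of Burstein, Iosevich and Krause \cite{BIK2}:
$$
K\le CM\sqrt{\log(e+M)},\qquad M=L\sqrt{(N/m)\log 2m}.
$$
For the Walsh system and proportional subsystems, Bourgain showed that a factor $\sqrt{\log N}$ is necessary (see \cite{GMPT}). For the DFT we record a classical obstruction.

\begin{observation}[One term is not enough]\label{single}
Fix $\alpha>0$. For any choice of at least $\alpha N$ characters of $\Z_N$, the best constant in \eqref{equiv} tends to infinity with $N$.
\end{observation}

\begin{proof}
By Szemer\'edi's theorem, the chosen frequencies contain a progression $\{u+jh:|j|<\ell\}$ with $\ell\to\infty$. The function $f=\ell^{-1}\chi_u\,|\sum_{j=0}^{\ell-1}\chi_{jh}|^2$ has $\|f\|_{L_1}=1$ and $\|f\|_{L_2}^2\ge 2\ell/3$.
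\end{proof}

\subsection{Hashing the coefficients}

Instead of setting $m$ coefficients to zero, we set $m$ signed sums of coefficients to zero.

\begin{definition}[Hashing matrix]
Let $1\le m\le N$ and $B=\lceil N/m\rceil$. Take $m$ buckets with $\lfloor N/m\rfloor$ or $B$ slots each, and $N$ slots in total. Place the indices $1,\dots,N$ in the slots by a uniformly random bijection. Let $s_1,\dots,s_N$ be independent symmetric signs, independent of the placement. The $m\times N$ hashing matrix $S$ is defined by
$$
(Sa)_b=\sum_{i\in b}s_ia_i\quad\text{for each bucket } b .
$$
\end{definition}

Note that $N\le Bm\le 2N$. The kernel of $S$ has codimension $m$. It is spanned by the vectors $s_ie_i-s_{i'}e_{i'}$ with $i$ and $i'$ in the same bucket.

\begin{theorem}[Kashin's theorem for binomials]\label{main}
Let $(\phi_i)_{i=1}^N$ be orthonormal, with $\|\phi_i\|_{L_\infty}\le L$. With probability at least $0.9$, every $f$ in the span of this system satisfies
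\begin{equation}\label{robust}
\|f\|_{L_2}\le C\|S\hat f\|_2+K\|f\|_{L_1},
\end{equation}
where
\begin{equation}\label{K}
K=CL\sqrt{B\log(2LB)} .
\end{equation}
In particular, \eqref{equiv} holds with this $K$ on a subspace of codimension $m$ spanned by functions of the form $\phi_i\pm\phi_{i'}$.
\end{theorem}

The theorem is sharp in two respects. The number of terms cannot be reduced, by Observation~\ref{single}. Also, for a system on $N$ points with $L=O(1)$ and $\log N\le m\le N/2$, no subspace of codimension $m$ has a constant of smaller order than \eqref{K}, whatever it is spanned by \cite{GG}.

We deduce Theorem~\ref{main} from an inequality that needs no orthogonality.

\begin{theorem}[Hashing inequality]\label{general}
Let $2\le r<\infty$, $r'=r/(r-1)$, and $\|\phi_i\|_{L_r}\le1$ for $i=1,\dots,N$. With probability at least $0.9$, every $g\in L_{r'}$ satisfies
$$
\|\hat g\|_2\le C\|S\hat g\|_2+C\sqrt{rB}\,\|g\|_{L_{r'}} .
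$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $t=c_0(LB)^{-2}$, where $c_0$ is a small absolute constant, and let $r=2\log(1/t)$. Then $t^{-2/r}=e$, so the inequalities of H\"older and Young give
$$
\|f\|_{L_{r'}}\le\|f\|_{L_1}^{1-2/r}\|f\|_{L_2}^{2/r}
\le e\big(\|f\|_{L_1}+t\|f\|_{L_2}\big).
$$
Theorem~\ref{general}, applied to the functions $\phi_i/L$, yields
$$
\|f\|_{L_2}\le C\|S\hat f\|_2+eCL\sqrt{rB}\,\big(\|f\|_{L_1}+t\|f\|_{L_2}\big).
$$
For small $c_0$ we have $eCL\sqrt{rB}\,t\le1/2$. The last term is then absorbed by the left side.
\end{proof}

\subsection{Orthogonal splittings}

\begin{corollary}[Splitting by a matching]\label{split}
Let $(\phi_i)_{i=1}^N$ be as in Theorem~\ref{main}, with $N$ even. There are a partition of the indices into pairs $\{i,i'\}$ and a sign $s$ for each pair, such that \eqref{equiv} holds with $K=CL\sqrt{\log 4L}$ on both of the orthogonal subspaces
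$$
\operatorname{span}\{\phi_i+s\phi_{i'}\},\qquad
\operatorname{span}\{\phi_i-s\phi_{i'}\}.
$$
\end{corollary}

\begin{proof}
Take $m=N/2$. Let $S'$ be obtained from $S$ by reversing the sign in the second slot of each bucket. Then $S'$ has the same distribution as $S$, and $\ker S'=(\ker S)^\perp$. With probability at least $0.8$, Theorem~\ref{main} applies to both matrices.
\end{proof}

It is known that $L_2$ splits into two orthogonal subspaces on which the $L_1$ and $L_2$ norms are equivalent \cite{Kr}. We can realize such a splitting by a signed permutation of the frequencies. In the next theorem $\hat f(n)$ denotes the usual Fourier coefficient.

\begin{theorem}[Splitting of $L_2(\T)$]\label{circle}
There are an involution $\pi$ of $\Z$ and signs $s_n=s_{\pi(n)}$ with the following properties. Define a unitary involution $\tau$ of $L_2(\T)$ by $\widehat{\tau f}(n)=s_n\hat f(\pi(n))$.

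(i) On each of the two eigenspaces of $\tau$, $\|f\|_{L_2}\le C\|f\|_{L_1}$.

(ii) Every sequence $(a_n)\in\ell_2(\Z)$ can be written as
$$
a_n=\hat F(n)+s_n\hat G(\pi(n)),\quad n\in\Z,
$$
with $\|F\|_{L_\infty},\|G\|_{L_\infty}\le C\|a\|_2$.
\end{theorem}

\begin{proof}
Apply Corollary~\ref{split} in each block of frequencies $\pm[2^k,2^{k+1})$, $k\ge1$. Let $\tau$ be the identity on the remaining block $\{-1,0,1\}$.

Let $f$ lie in an eigenspace of $\tau$. Its pieces $f_I$ in the blocks $I$ lie in the same eigenspace, so $\|f_I\|_{L_2}\le C\|f_I\|_{L_1}$. The Littlewood--Paley inequality in $L_{3/2}$ and Minkowski's inequality give
\begin{align*}
C\|f\|_{L_{3/2}}&\ge\Big\|\Big(\sum_I|f_I|^2\Big)^{1/2}\Big\|_{L_1}\\
&\ge\Big(\sum_I\|f_I\|_{L_1}^2\Big)^{1/2}\ge c\|f\|_{L_2}.
\end{align*}
Since $\|f\|_{L_{3/2}}\le\|f\|_{L_1}^{1/3}\|f\|_{L_2}^{2/3}$, part (i) follows.

For arbitrary $f\in L_2$, apply (i) to $f+\tau f$ and $f-\tau f$. This gives
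\begin{equation}\label{twonorms}
\|f\|_{L_2}\le C\big(\|f\|_{L_1}+\|\tau f\|_{L_1}\big).
\end{equation}
Let $h\in L_2$ have Fourier coefficients $a_n$. By \eqref{twonorms}, the functional $(f,\tau f)\mapsto\langle f,h\rangle$ has norm at most $C\|a\|_2$ on a subspace of $L_1\oplus_1L_1$. The Hahn--Banach theorem extends it to a pair $(F,G)$ of bounded functions. Since $\tau$ is self-adjoint, $h=F+\tau G$.
\end{proof}

\noindent{\bf Remark.} Signs alone are not enough. If $\pi$ is the identity, van der Waerden's theorem gives long progressions on which $s_n$ is constant, and the Fej\'er kernels on them violate \eqref{twonorms}.

\section{Proof of the hashing inequality}\label{s:proof}

Fix a small absolute constant $\e>0$, and then a much smaller absolute constant $\s_0=\s_0(\e)\le\e^4$. In this section $C$ and $c$ do not depend on $\e$ or $\s_0$. Put $\s=\s_0/B$, so that
$$
B\le1/\s,\qquad B\s\le\e^4 .
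$$
Let $T$ be the set of unit vectors $a\in\R^N$ of the form $a=\re\hat g$, where $r\|g\|_{L_{r'}}^2\le\s$.

\begin{proposition}\label{prop}
With probability at least $0.9$, every $a\in T$ satisfies $\|Sa\|_2>\e^2$.
\end{proposition}

This implies Theorem~\ref{general}. Indeed, by homogeneity, for each $g$ the vector $a=\re\hat g$ satisfies
$$
\|a\|_2\le\e^{-2}\|Sa\|_2\quad\text{or}\quad
\|a\|_2\le\sqrt{r/\s}\,\|g\|_{L_{r'}} .
$$
The same holds for the imaginary part of $\hat g$, and $S$ is real.

We may assume that $T$ is nonempty. The entries of $a\in T$ are at most $\sqrt\s$ in modulus, so $N\s\ge1$. Hence $m\ge N/B\ge1/\s_0$.

The idea of the proof is that the level sets of vectors in $T$ have short descriptions. A small level set is so unlikely to meet a bucket twice that we can afford $\log N$ bits per entry of its description. Thus the large entries of $a$ find nothing to cancel against. For the remaining entries the descriptions are much cheaper, and the random signs prevent cancellation.

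\subsection{Short descriptions}

For $v\in L_r$, let $G(v)=\|v\|_{L_r}^{2-r}|v|^{r-2}v$, with $G(0)=0$. We use the standard smoothness inequality
\begin{multline}\label{smooth}
\|v+h\|_{L_r}^2\le\|v\|_{L_r}^2+2\re\langle G(v),h\rangle\\
+(r-1)\|h\|_{L_r}^2 ;
\end{multline}
see, for example, \cite[Section 2.1]{BIK1}. For an integer $j\ge0$ and $z\in\Z^N$, define $u^{j,z}\in\R^N$ by
$$
u^{j,z}_i=\re\Big\langle G\Big(\frac{2^{-j}}{r}\sum_kz_k\phi_k\Big),\phi_i\Big\rangle .
$$

\begin{lemma}[Descriptions]\label{describe}
For every $a\in T$ there are $z_0,z_1,\ldots\in\Z^N$ such that
$$
\|a-u^{j,z_j}\|_\infty\le2^{-j}\ \text{ for all } j,\qquad
\sum_j4^{-j}\|z_j\|_1\le2\s .
$$
\end{lemma}

\begin{proof}
Write $a=\re\hat g$ as in the definition of $T$, and consider
$$
P(v)=\tfrac12\|v\|_{L_r}^2-\re\langle g,v\rangle .
$$
We have $P(0)=0$ and $P\ge-\frac12\|g\|_{L_{r'}}^2\ge-\s/(2r)$.

Start from $v=0$ and run stages $j=0,1,\dots$. At stage $j$, as long as some $i$ satisfies
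$$
|a_i-\re\langle G(v),\phi_i\rangle|>2^{-j},
$$
add $\pm2^{-j}\phi_i/r$ to $v$, with the sign of this difference. By \eqref{smooth}, each update decreases $P$ by at least
$$
\frac{4^{-j}}{r}-\frac{(r-1)4^{-j}}{2r^2}\ge\frac{4^{-j}}{2r}.
$$
So every stage terminates, and the numbers $k_j$ of updates satisfy $\sum_j4^{-j}k_j\le\s$.

After stage $j$ we have $v=2^{-j}r^{-1}\sum_k(z_j)_k\phi_k$ for some $z_j\in\Z^N$ with
$$
\|z_j\|_1\le\sum_{h\le j}2^{j-h}k_h .
$$
Multiplying by $4^{-j}$ and summing over $j$ completes the proof.
\end{proof}

Put
$$
A(j,z)=\{i:\ |u^{j,z}_i|\ge2\cdot2^{-j}\}.
$$
For $a\in T$, with $z_j$ as in the lemma, the sets $A_j=A(j,z_j)$ satisfy
\begin{equation}\label{sandwich}
\{i:|a_i|\ge3\cdot2^{-j}\}\subseteq A_j\subseteq\{i:|a_i|\ge2^{-j}\}.
\end{equation}
In particular,
\begin{equation}\label{sizes}
|A_j|\le4^j,\qquad\sum_j4^{-j}|A_j|\le\tfrac43 .
\end{equation}
Call a pair $(j,z)$ \emph{admissible} if $\|z\|_1\le2\s4^j$ and $|A(j,z)|\le4^j$. Every pair $(j,z_j)$ is admissible. Admissibility does not depend on $S$.

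For real $0<n\le N$ we have
\begin{equation}\label{count}
\#\{z\in\Z^N:\|z\|_1\le n\}\le(11N/n)^n .
\end{equation}
For integer $n$ this follows from the bound $2^n\binom{N+n}{n}$. It extends to real $n$ because the right side is increasing in $n$ and is at least $1$.

We use two overlapping ranges of levels. Call $j$
\begin{align*}
&\text{\emph{coarse} if } 4^j\le\s^3N,\\
&\text{\emph{fine} if } \s^6N\le4^j\le N/\e .
\end{align*}
There are at most $C\log(1/\s)$ fine levels. By \eqref{count}, the number of admissible pairs at a fine level $j$ is at most
$$
\exp\big(2\s4^j\log(6\s^{-7})\big)\le\exp(\s^{3/4}4^j).
$$
If $2\s4^j<1$, the only admissible $z$ is $0$, for which $u^{j,z}=0$ and $A(j,z)$ is empty. At all other levels, $\s^{1/2}4^j\ge\s^{-1/2}/2$. Therefore, for every fixed $\gamma>0$,
\begin{equation}\label{union}
\sum_{\substack{(j,z)\text{ admissible}\\ j\text{ fine},\ z\ne0}}
\exp(-\gamma\s^{1/2}4^j)\longrightarrow0\quad\text{as }\s_0\to0,
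\end{equation}
uniformly in $N$ and $m$.

\subsection{The random partition}

For a set $A$ of indices, define its number of collisions by
$$
\col(A)=|A|-\#\{b:\ b\cap A\ne\emptyset\}.
$$
This quantity is monotone in $A$. For a family $D$ of buckets, $\bigcup D$ denotes the set of indices that they contain.

\begin{lemma}[Occupancy]\label{partition}
With probability at least $0.95$, the following holds for all admissible $(j,z)$, with $A=A(j,z)$.

(i) If $j$ is coarse and $\rho_j=(4^j/N)^{1/3}$, then
$$
\col(A)\le7\big(\|z\|_1+\rho_j4^j\big).
$$

(ii) If $j$ is fine and $D$ is any family of at most $\e m$ buckets, then
$$
\Big|A\cap\bigcup D\Big|\le2|D|+\e^{1/4}|A|+\s^{1/2}4^j .
$$
\end{lemma}

\begin{proof}
The case $z=0$ is trivial in both parts.

(i) Write $\rho=\rho_j$, and note that $\rho\le\s\le1/B$. Place the elements of $A$ one at a time. Given the past, each element lands in a bucket already met by $A$ with probability at most
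$$
\frac{4^jB}{N-4^j}\le2\rho^3B\le2\rho^2 .
$$
Let $n=\|z\|_1\ge1$, $n'=n+\rho4^j$ and $t=7n'$. Then
$$
\P\{\col(A)\ge t\}\le\Big(\frac{2e\rho^24^j}{t}\Big)^t\le\rho^{7n'}.
$$
We have $\rho^4N\le n'\le N$. By \eqref{count}, the number of $z$ with $\|z\|_1=n$ is at most $(11\rho^{-4})^{n'}\le\rho^{-5n'}$. Hence the total probability of failure is at most
$$
\sum_{j\text{ coarse}}\ \sum_{n\ge1}\rho_j^{2n}\le C\s^2 .
$$

(ii) Fix a nonempty $D$, put $x=|D|/m\le\e$, and let $t$ be the right side of the claimed bound. Any $k$ given indices all land in $D$ with probability at most $(B|D|/N)^k\le(2x)^k$. Since $t\ge\e^{1/4}|A|\ge x^{1/4}|A|$ and $\e$ is small,
$$
\P\Big\{\Big|A\cap\bigcup D\Big|\ge t\Big\}
\le\big(2e\,x^{3/4}\big)^t\le(x/e)^{2t/3}.
$$
There are at most $(e/x)^{|D|}$ families of size $|D|$. So the probability that (ii) fails for this $A$ and some $D$ is at most
$$
\sum_{d\ge1}(\e/e)^{d/3}\exp(-\s^{1/2}4^j)\le\exp(-\s^{1/2}4^j).
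$$
It remains to apply \eqref{union}.
\end{proof}

\subsection{The random signs}

Now fix the partition into buckets. Let $a_b$ denote the restriction of $a$ to the bucket $b$. To an admissible pair $(j,z)$ with $j$ fine, attach the weights
$$
w^{j,z}_b=\min\Big\{\s^{-1/4}2^{-j},\ \max_{i\in b\cap A(j,z)}|u_i^{j,z}|\Big\},
$$
where the maximum over the empty set is $0$. Let $\mathcal W\subset\R^m$ consist of those $w^{j,z}$ that have Euclidean norm at most $2$, together with the constant vector with entries $m^{-1/2}$. This family does not depend on the signs.

\begin{lemma}[No cancellation on average]\label{signs}
With probability at least $0.95$ over the signs, all $w\in\mathcal W$ and $a\in T$ satisfy
$$
\sum_bw_b\|a_b\|_2\le C\big(\|Sa\|_2+\e^2\big).
$$
\end{lemma}

\begin{proof}
Fix a nonzero $w\in\mathcal W$, and let $b(i)$ be the bucket containing $i$. Put
\begin{align*}
Z&=\sup_{a\in T}\sum_bw_b\big(\E|(Sa)_b|-|(Sa)_b|\big),\\
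Y&=\sup_{a\in T}\sum_is_iw_{b(i)}a_i .
\end{align*}
Different buckets carry independent signs, and $T$ is symmetric. Symmetrize with one new sign per bucket, and apply the contraction principle for convex increasing functions \cite[Theorem 4.12]{LT} to remove the absolute values. The new signs are absorbed by the $s_i$, and we obtain
\begin{equation}\label{contract}
\E e^{\lambda Z}\le\E e^{4\lambda Y}\qquad(\lambda>0).
\end{equation}

Averaging \eqref{smooth} over one sign at a time gives
$$
\E\Big\|\sum_is_iw_{b(i)}\phi_i\Big\|_{L_r}^2\le r\sum_iw_{b(i)}^2\le4rB .
$$
By the definition of $T$, it follows that $\E Y\le2\sqrt{B\s}\le2\e^2$.

As a function of $(s_i)$, the variable $Y$ is convex and $\|w\|_\infty$-Lipschitz in the Euclidean norm. By Talagrand's concentration inequality (see \cite[Theorem 6.10]{BLM}),
$$
\E e^{\lambda(Y-\E Y)}\le C\exp(C\lambda^2\|w\|_\infty^2)\qquad(\lambda>0).
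$$
Together with \eqref{contract} and Markov's inequality, this gives
$$
\P\{Z>9\e^2\}\le C\exp\big(-c\e^4/\|w\|_\infty^2\big).
$$
For $w=w^{j,z}$ we have $\|w\|_\infty^{-2}\ge\s^{1/2}4^j$. For the constant vector we have $\|w\|_\infty^{-2}=m\ge1/\s_0$. By \eqref{union}, if $\s_0$ is small enough then, with probability at least $0.95$, we have $Z\le9\e^2$ for all $w\in\mathcal W$.

Finally, $\E|(Sa)_b|\ge c\|a_b\|_2$ by Khintchine's inequality, and $\sum_bw_b|(Sa)_b|\le2\|Sa\|_2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop}}

Assume that the conclusions of Lemmas~\ref{partition} and~\ref{signs} hold, and suppose that some $a\in T$ has $\|Sa\|_2\le\e^2$. We will show that $\|a\|_2<1$, a contradiction. By the \emph{mass} of a set of entries we mean the sum of their squares.

In each bucket $b$, choose an entry of largest modulus $M_b$ and call it the \emph{leader}. For $0<t\le1$, let $j(t)$ be the least $j$ with $3\cdot2^{-j}\le t$. Then
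\begin{equation}\label{level}
9/t^2\le4^{j(t)}<36/t^2 .
\end{equation}
Thus a nonzero entry $a_i$ has $a_i^2\le36\cdot4^{-j}$ and $i\in A_j$, where $j=j(|a_i|)$.

Put
$$
t_0=6\sqrt{\e/N},\qquad t_1=\s^{-3}/\sqrt N .
$$
Call an entry \emph{small}, \emph{medium} or \emph{large} according as its modulus lies below $t_0$, in $[t_0,t_1]$, or above $t_1$. The small entries have mass at most $36\e$. By \eqref{level}, the level $j(t)$ is fine whenever $t\in[t_0,t_1]$ and $t\le1$.

\smallskip
\emph{Step 1: the large entries have mass at most $C\e^4$.}
Let $\beta=6(\s^3N)^{-1/2}$, and note that $2B\beta\le t_1$. Let $\nu_b^2$ be the mass of the entries in $b$, other than the leader, that have modulus at least $\beta$. By \eqref{level}, these entries belong to coarse levels.

The number of non-leaders of modulus at least $3\cdot2^{-j}$ equals the number of collisions of the set $\{i:|a_i|\ge3\cdot2^{-j}\}$. By \eqref{sandwich}, this is at most $\col(A_j)$. Lemma~\ref{partition}(i) and Lemma~\ref{describe} therefore give
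\begin{align*}
\sum_b\nu_b^2&\le36\sum_{j\text{ coarse}}4^{-j}\col(A_j)\\
&\le C\Big(2\s+\sum_{j\text{ coarse}}\rho_j\Big)\le C\s .
\end{align*}
If the leader of $b$ is large, the triangle and Cauchy--Schwarz inequalities give
$$
M_b\le|(Sa)_b|+B\beta+\sqrt B\,\nu_b,
$$
and $B\beta\le M_b/2$. So the large leaders have mass at most
$$
8\|Sa\|_2^2+8B\sum_b\nu_b^2\le C\e^4 .
$$
The other large entries are counted in $\sum_b\nu_b^2$.

\smallskip
\emph{Step 2: the leaders have mass at most $C\e$.}
Only the medium leaders remain to be estimated. Since $t_1/t_0\le\s^{-4}$, their moduli are covered by at most $20$ intervals $[t,\s^{-1/5}t]$ with $t\in[t_0,t_1]$ and $t\le1$. Fix one such interval, and put $j=j(t)$, $u=u^{j,z_j}$ and $w=w^{j,z_j}$.

On $A_j$ we have $|u_i|\le|a_i|+2^{-j}\le2|a_i|$. Hence $\|w\|_2\le2$, so $w\in\mathcal W$. If $M_b$ lies in our interval, then by \eqref{level}
$$
3\cdot2^{-j}\le M_b\le\s^{-1/4}2^{-j}.
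$$
The leader of $b$ then belongs to $A_j$, and $w_b\ge\frac23M_b$. By Lemma~\ref{signs}, the leaders with moduli in our interval have mass at most
$$
\tfrac32\sum_bw_b\|a_b\|_2\le C\e^2 .
$$
Adding the small and large leaders, we obtain
\begin{equation}\label{leaders}
\sum_bM_b^2\le C\e .
\end{equation}

\smallskip
\emph{Step 3: the medium entries have mass at most $C\e^{1/4}$.}
Lemma~\ref{signs} with the constant weights gives
$$
\sum_b\|a_b\|_2\le C\e^2\sqrt m .
$$
So the family
$$
D=\big\{b:\ \|a_b\|_2\ge\sqrt{\e/m}\big\}
$$
has at most $C\e^{3/2}m\le\e m$ members. The entries outside these buckets have mass at most $\e$.

Let $D_j=\{b\in D:M_b\ge3\cdot2^{-j}\}$. Summing a geometric series and using \eqref{leaders}, we get
$$
\sum_j4^{-j}|D_j|\le\sum_bM_b^2\le C\e .
$$
If $a_i$ is a medium entry in a bucket of $D$, then $i\in A_j\cap\bigcup D_j$ for the fine level $j=j(|a_i|)$. By Lemma~\ref{partition}(ii) and \eqref{sizes}, such entries have mass at most
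\begin{multline*}
36\sum_{j\text{ fine}}4^{-j}\big(2|D_j|+\e^{1/4}|A_j|+\s^{1/2}4^j\big)\\
\le C\e+C\e^{1/4}+C\s^{1/2}\log(1/\s)\le C\e^{1/4}.
\end{multline*}

Altogether $1=\|a\|_2^2\le C\e^{1/4}$, which is false for small $\e$. This proves Proposition~\ref{prop}, and with it Theorems~\ref{general} and~\ref{main}. \hfill$\blacksquare$

\medskip
\noindent{\bf Remark} \emph{(Other spaces).} The proof uses nothing about $L_r$ beyond \eqref{smooth}. So Theorem~\ref{general} holds for vectors $\phi_i$ in the unit ball of any Banach space whose norm satisfies such an inequality, with $g$ in the dual space.

\medskip
\noindent{\bf Remark} \emph{(History).}
The descent in Lemma~\ref{describe}, with one potential for all scales, is due to Burstein, Iosevich and Krause \cite{BIK1}. It plays the role that majorizing measures play in \cite{T}. Our only change is to record the state as an integer vector, so that $n$ updates cost about $n\log(N/n)$ bits instead of $n\log N$. Lemma~\ref{signs} is a weighted form of the symmetrization and contraction argument behind Mendelson's small-ball method \cite{M}.

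The matrix $S$ is a balanced version of the CountSketch of Charikar, Chen and Farach-Colton \cite{CCF}. The idea of hashing the rows of a Fourier matrix comes from Nelson, Price and Wootters \cite{NPW}. With buckets of polylogarithmic size, they proved the restricted isometry property of order $k$ with $O(k\log N\log^2(k\log N))$ rows. Bourgain, Dirksen and Nelson \cite{BDN} studied sparse embeddings of general sets, also with logarithmic losses.

\section{Frames and sparse recovery}\label{s:frames}

Let $\Phi$ be an $N\times N$ unitary matrix with entries bounded by $L/\sqrt N$. The DFT, cosine and Walsh matrices are examples with $L\le\sqrt2$. Apply Theorem~\ref{main} to the conjugated rows of $\sqrt N\Phi$, viewed as functions on $N$ points with the uniform measure. With probability at least $0.9$ we obtain
\begin{equation}\label{matrix}
\|x\|_2\le C\|S\Phi x\|_2+\frac{K}{\sqrt N}\|x\|_1\quad\text{for all }x\in\C^N,
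\end{equation}
where $K$ is given by \eqref{K}.

\subsection{Kashin's representations from one Fourier transform}

Let $N/2\le n<N$ and $m=N-n$. Let $W$ be an $n\times N$ matrix whose rows form an orthonormal basis of $\ker S$. Within each bucket we take the vectors
$$
\frac{(1,\dots,1,-k,0,\dots,0)}{\sqrt{k(k+1)}}\qquad(k\text{ ones}),
$$
multiplied entrywise by the signs $s_i$. Then $W$ and $W^*$ can be applied in $O(N)$ operations, using partial sums. The matrix $U=W\Phi$ has orthonormal rows, so its columns form a tight frame in $\C^n$. When $N=2n$, each row of $U$ is a normalized signed sum of two rows of $\Phi$.

Following \cite{LV}, we say that $U$ satisfies the uncertainty principle with parameters $\eta,\delta$ if $\|Ux\|_2\le\eta\|x\|_2$ whenever $x$ has at most $\delta N$ nonzero entries.

\begin{theorem}[Hashed Fourier frames]\label{frames}
With probability at least $0.9$, the following holds, with $K$ as in \eqref{K}.

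(i) The columns of $U$ have Kashin's representations of level $K$.

(ii) The matrix $U$ satisfies the uncertainty principle with parameters $\eta=1-c/B$ and $\delta=1/(4K^2)$.
\end{theorem}

\begin{proof}
Assume \eqref{matrix}. For $y\in\C^n$, the vector $x=U^*y$ satisfies $S\Phi x=SW^*y=0$ and $\|x\|_2=\|y\|_2$. Hence
$$
\|y\|_2\le\frac{K}{\sqrt N}\|U^*y\|_1 .
$$
This says that the support function of the unit ball of $\C^n$ is dominated by that of the set $KN^{-1/2}U\{a:\|a\|_\infty\le1\}$. So the ball is contained in this set, which is (i).

If $x$ has at most $\delta N$ nonzero entries, the last term of \eqref{matrix} is at most $\|x\|_2/2$. Thus $\|x\|_2\le2C\|S\Phi x\|_2$. The rows of $S$ are orthogonal, have squared norm at most $B$, and span $(\ker S)^\perp$. Therefore
$$
\|S\Phi x\|_2^2\le B\big(\|x\|_2^2-\|Ux\|_2^2\big),
$$
and (ii) follows.
\end{proof}

In terms of the redundancy $\lambda=N/n\in(1,2]$, the level in (i) for $L=O(1)$ is
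$$
K=O\Big(\sqrt{\frac1{\lambda-1}\log\frac2{\lambda-1}}\Big).
$$
This is the order attained by a random orthogonal matrix.

\medskip
\noindent{\bf Remark} \emph{(Computing the representation).}
For a tight frame that satisfies the uncertainty principle, the algorithm of \cite{LV} produces coefficients of level $(1-\eta)^{-1}\delta^{-1/2}$. After $t$ multiplications by each of $U$ and $U^*$, its relative error is at most $\eta^t$. By (ii), it gives level $O(BK)$ for our frames. So for the DFT and any fixed redundancy in $(1,2]$, a representation of bounded level and relative error $\xi\le1/2$ is computed in $O(N\log N\log(1/\xi))$ operations.

\subsection{Sparse recovery}

For $x\in\C^N$, let $e_k(x)$ denote the $\ell_1$ distance from $x$ to the set of $k$-sparse vectors.

\begin{corollary}[Optimal number of measurements]\label{cs}
Let $1\le k\le N$ and $CL^2k\log(2LN/k)\le m\le N$. With probability at least $0.9$, the following holds for all $x\in\C^N$, $\xi\ge0$ and $y\in\C^m$ with $\|y-S\Phi x\|_2\le\xi$. If $x^\#$ minimizes $\|z\|_1$ subject to $\|y-S\Phi z\|_2\le\xi$, then
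$$
\|x^\#-x\|_2\le\frac{e_k(x)}{\sqrt k}+C\xi .
$$
\end{corollary}

\begin{proof}
The assumption on $m$ gives $K/\sqrt N\le1/(4\sqrt k)$. Let $h=x^\#-x$, so that $\|S\Phi h\|_2\le2\xi$. Let $I$ index the $k$ largest entries of $x$. From $\|x^\#\|_1\le\|x\|_1$ we get $\|h_{I^c}\|_1\le\|h_I\|_1+2e_k(x)$, and therefore
$$
\|h\|_1\le2\sqrt k\,\|h\|_2+2e_k(x).
$$
Substituting this into \eqref{matrix} gives
$$
\|h\|_2\le C\xi+\frac12\|h\|_2+\frac{e_k(x)}{2\sqrt k},
$$
as required.
\end{proof}

For $L=O(1)$, the order $k\log(2N/k)$ is optimal for guarantees of this form, by the lower bound of \cite{GG}; see \cite{KT}. The measurements cost one transform and at most $N$ signed additions. Ailon and Rauhut \cite{AR} reached the optimal number of rows with a product of several transforms, for $k$ up to about $\sqrt N$. Corollary~\ref{cs} has no such restriction on $k$. Note that \eqref{matrix} is a one-sided estimate. It suffices for all the consequences above, but we have not proved the two-sided restricted isometry property for $S\Phi$.

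\end{document}
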